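\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\bx}{\mathsf{x}}
\newcommand{\by}{\mathsf{y}}
\newcommand{\bh}{\mathsf{h}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\kA}{\mathsf{A}}
\newcommand{\kB}{\mathsf{B}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The essential rate of mixing of frame flows]{The essential rate of mixing of frame flows for convex cocompact locally symmetric spaces}
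\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a Zariski dense torsion-free convex cocompact subgroup of a simple Lie group $G$ of rank one. We prove that the correlations of $\alpha$-H\"older functions under the frame flow on $\Gamma\backslash G$ have a finite resonance expansion with remainder $O(e^{-\eta t})$ for every $\eta<\min(\alpha,\kappa_\Gamma/2)$. Here $\kappa_\Gamma>0$ is the exponent with which the Patterson--Sullivan measure decays near horizontal hyperplanes. For real hyperbolic manifolds this range is optimal when $\alpha\le\kappa_\Gamma/2$, and it is always optimal up to a factor depending only on the dimension. The key step is a fractal uncertainty principle with exponent $\kappa_\Gamma/2$ which is uniform over the representations of the holonomy group. This strengthens the exponential mixing theorem of Chow--Sarkar.
\end{abstract}

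\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\mathbb H^n_{\mathbb K}$ be a real, complex, quaternionic or octonionic hyperbolic space and let $G$ be the identity component of its isometry group. Let $\Gamma<G$ be Zariski dense, torsion-free and convex cocompact, with critical exponent $\delta$. The frame flow is the right action on $\Gamma\backslash G$ of a one-parameter group $A=\{a_t\}$ which induces the geodesic flow on the unit tangent bundle $\Gamma\backslash G/M$. It preserves the Bowen--Margulis--Sullivan probability measure $\m$, whose support $\Omega\subset\Gamma\backslash G$ is compact. Winter \cite{Win15} showed that it is mixing. Chow--Sarkar \cite{CS22}, extending the work of Sarkar--Winter \cite{SW21} for $\mathbb K=\R$, showed that
\[
\mathcal C_{\phi,\psi}(t)=\int\phi(ga_t)\psi(g)\,d\m(g)
\]
converges exponentially fast for H\"older functions, at an unspecified rate.

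In this paper we give an explicit rate, valid after finitely many resonant terms are taken into account. Let $N^+$ be the unstable horospherical group, $|\cdot|$ its Carnot--Carath\'eodory norm, and $\pi$ the projection to its abelianization. For $g\in\Omega$, let $\mu_g^+$ be the Patterson--Sullivan measure of $gN^+$, regarded as a measure on $N^+$. Define $\kappa_\Gamma$ to be the supremum of all $\kappa$ for which
\begin{equation}\label{eq:kappa}
\mu_g^+\{x:|x|\le1,\ |\langle\pi x,w\rangle-r|\le\e\}\le C_\kappa\e^\kappa
\end{equation}
for all $g\in\Omega$, unit vectors $w$, $r\in\R$ and $\e>0$. Clearly $\kappa_\Gamma\le\min(1,\delta)$, and Khalil \cite[\S1.3]{Kha23} proved that $\kappa_\Gamma>0$. Since balls of radius $\e$ centered on the support have measure $\asymp\e^\delta$, we have $\kappa_\Gamma=\delta$ for surfaces and $\kappa_\Gamma=1$ for cocompact lattices.

\begin{theorem}\label{thm:main}
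Let $\alpha\in(0,1]$ and
\[
0<\eta<\min\Bigl(\alpha,\frac{\kappa_\Gamma}2\Bigr).
\]
There exist $C>0$ and finitely many $z_j\in\mathbb C$ with $-\eta\le\Re z_j<0$, integers $k_j\ge0$, and continuous linear functionals $l_j,l_j'$ on $C^{0,\alpha}(\Omega)$, such that for all $\phi,\psi\in C^{0,\alpha}(\Omega)$ and $t>0$,
\[
\Bigl|\mathcal C_{\phi,\psi}(t)-\m(\phi)\m(\psi)-\sum_jt^{k_j}e^{z_jt}l_j(\phi)l_j'(\psi)\Bigr|\le Ce^{-\eta t}\|\phi\|_{C^{0,\alpha}}\|\psi\|_{C^{0,\alpha}}.
\]
\end{theorem}

One finite sum serves for all $M$-types together. The theorem implies exponential mixing, and its proof does not use the main theorem of \cite{CS22}. Our second theorem shows that both $\alpha$ and $\kappa_\Gamma$ have to appear in the rate.

\begin{theorem}\label{thm:upper}
Let $\mathbb K=\R$, and let $\eta_{\rm ess}(\alpha)$ be the supremum of all $\eta$ for which the conclusion of Theorem \ref{thm:main} holds. There exists $C_n$, depending only on $n$, such that
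\[
\min(\alpha,\kappa_\Gamma/2)\le\eta_{\rm ess}(\alpha)\le\min(\alpha,C_n\kappa_\Gamma).
\]
\end{theorem}

The closest earlier result is due to Khalil \cite{Kha23}. For the \emph{geodesic} flow on geometrically finite locally symmetric spaces, he obtained a finite resonance expansion with an inexplicit rate depending only on non-concentration parameters. For frame flows, Kelmer--Khalil--Sarkar \cite{KKS26} express a rate in terms of the strong spectral gap when $\mathbb K=\R$ and $\delta>(n-1)/2$, and Guillarmou--K\"uster \cite{GK21} study the resonances on closed hyperbolic $3$-manifolds. Exponential mixing of frame flows has also been extended to real hyperbolic manifolds with cusps \cite{LPS23} and to the ergodic case in variable curvature \cite{Wu26}.

The parallel problem for the Selberg zeta function has been studied mostly for surfaces. Bourgain--Dyatlov \cite{BD17} found an essential gap depending only on $\delta$; see \cite{DJ18,CD26,Soa26} for quantitative results and \cite{BLT23} for higher dimensions. For surfaces our exponent $\kappa_\Gamma/2$ equals $\delta/2$, the value predicted by Jakobson--Naud \cite{JN12}. We do not determine $\eta_{\rm ess}(\alpha)$ exactly when $\alpha>\kappa_\Gamma/2$, we prove no upper bound for $\mathbb K\ne\R$, and we do not locate the $z_j$.

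\subsection{Outline of the proof of Theorem \ref{thm:main}}
Following the principle of Dyatlov--Zahl \cite{DZ16} and Dyatlov--Zworski \cite{DZw20}, we bound the transfer operators by a fractal uncertainty principle. After linearizing the holonomy, we must show that an operator with kernel $e^{i\omega(x,y)}$, acting between $L^2$ spaces of Patterson--Sullivan measures, has norm at most $\|\omega\|^{-\kappa_\Gamma/2+o(1)}$. Here $\omega$ is an arbitrary bilinear form.

As in the work of Dyatlov--Jin \cite{DJ17}, an operator of frequency $e^{2u}$ factors through operators of frequency $e^u$. We introduce a variant of the Schatten norm which is submultiplicative under this factorization, and study the operators for which submultiplicativity is nearly an equality. This strategy is inspired by the work of Hochman \cite{Hoc14}, Shmerkin \cite{Shm19} and Orponen \cite{Orp24} on dimensions of measures.

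Suppose the desired bound fails. Then there are many nearly extremal operators along a single stable leaf. Moving a distance $e^{-u}$ along that leaf does not change the two factors, but it inserts a quadratic phase between them. Araki's trace inequality bounds the norm of the product by a sum over rectangles, and a Dolgopyat argument shows that the quadratic phase produces cancellation in this sum. The cancellation is tiny, but any exponential gain contradicts extremality. Its size therefore does not enter the final exponent.

\subsection{Organization of the paper}
Section \ref{sec:prelim} fixes notation. In \S\ref{sec:transfer} we deduce Theorem \ref{thm:main} from an uncertainty principle with holonomy, which is reduced to a scalar one in \S\ref{sec:model}. Sections \ref{sec:cancel} and \ref{sec:extremal} prove the scalar statement and are the core of the paper. Theorem \ref{thm:upper} is proved in \S\ref{sec:upper}.

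\section{Preliminaries}\label{sec:prelim}
Throughout, $\kappa$ denotes a number in $(0,\kappa_\Gamma)$. Implied constants may depend on $\Gamma$ and on exponents which have been fixed.

\subsection{Lie theory}
As in \cite{CS22}, write $\mathfrak n^\pm=\s^\pm\oplus[\s^\pm,\s^\pm]$, where $\Ad_{a_t}$ acts on $\s^\pm$ by $e^{\mp t}$. Let $d=\dim\s^\pm$ and let $\pi:N^\pm\to\s^\pm$ be the abelianization maps. We use $M$-invariant inner products, so that $AM$ acts on $\s^\pm$ by similarities. We will need the identity
\begin{equation}\label{eq:bracket}
[\s^-,\s^+]=\mathfrak a\oplus\mathfrak m
\end{equation}
from \cite[Proposition 4.4]{CS22}.

Write elements of $N^+AMN^-$ as $g=\bx(g)\bh(g)\by(g)^{-1}$, and define $\tau(g)$ by $\bh(g)\in a_{\tau(g)}M$. Whenever the terms are defined,
\begin{equation}\label{eq:cocycle}
\begin{aligned}
\bx(gg')&=\bx(g)\cdot\bh(g)\,\bx(\by(g)^{-1}g')\,\bh(g)^{-1},\\
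\by(gg')&=\by(g')\cdot\bh(g')^{-1}\,\by(g\,\bx(g'))\,\bh(g'),\\
\bh(gg')&=\bh(g\,\bx(g'))\,\bh(g')=\bh(g)\,\bh(\by(g)^{-1}g').
\end{aligned}
\end{equation}
For $x\in N^+$, let $Q(x):\s^-\to\s^+$ be $\Ad_{x^{-1}}$ followed by the projection to $\s^+$. For small $y\in N^-$, Taylor's formula gives
\begin{align}
\bh(y^{-1}x)&=\exp\bigl(-[\pi y,\pi x]+O(|x||y|(|x|+|y|))\bigr)&&\text{for small }x,\label{eq:taylorh}\\
\pi\bx(yx)&=\pi x+Q(x)\pi y+O(|y|^2)&&\text{for bounded }x.\label{eq:taylorx}
\end{align}
The grading of $\mathfrak g$ gives
\begin{equation}\label{eq:Q}
Q(xx')=Q(x)+\ad_{\pi x'}\ad_{\pi x}+Q(x'),\qquad\|Q(x')\|\lesssim|x'|^2.
\end{equation}
For nonzero $\zeta\in\s^+$, the map $\ad_\zeta^2:\s^-\to\s^+$ is invertible by the representation theory of $\mathfrak{sl}_2$. Taking $\zeta$ parallel to $\pi x$, we deduce that for all $\lambda\in\s^+$,
\begin{equation}\label{eq:nondeg}
\text{the linear map }\zeta\mapsto(\ad_\zeta\ad_{\pi x})^{\mathsf T}\lambda\text{ has norm }\asymp|\lambda||\pi x|.
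\end{equation}

\subsection{Markov section and symbolic dynamics}
Fix a Markov section of sufficiently small size, as in \cite[\S2]{CS22} and \cite[\S\S3--4]{SW21}, and let $\mathsf f_k\in G$ lift the center of the $k$th rectangle. We record its standard properties in the above coordinates.

The unstable and stable sides of the $k$th rectangle correspond to small compact sets $X_k\subset N^+$ and $Y_k\subset N^-$ containing $e$, with Patterson--Sullivan measures $\mu^+$ and $\mu^-$. We identify them with the spaces of admissible futures and pasts of the letter $k$. The coding maps are injective outside null sets.

An admissible word $w$ from $j$ to $k$ determines an element $g_w\in\mathsf f_j^{-1}\Gamma\mathsf f_k$. Words are concatenated along a common letter, and $g_{vw}=g_vg_w$. A word with a single letter has $g_w=e$. For $x\in X_k$ and $y\in Y_j$, concatenation is given by
\[
wx=\bx(g_wx)\in X_j,\qquad yw=\by(y^{-1}g_w)\in Y_k,
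\]
and we have
\[
d\mu^+(wx)=e^{-\delta\tau(g_wx)}d\mu^+(x),\qquad d\mu^-(yw)=e^{-\delta\tau(y^{-1}g_w)}d\mu^-(y).
\]
Put $y_w=\by(g_w)$ and $\ell(w)=\tau(g_w)$. The length $\ell(w)$ is comparable to the number of transitions in $w$, and $\ell(vw)=\ell(v)+\ell(w)+O(1)$.

The map $\Pi(y,x,h)=\Gamma\mathsf f_k\,x\,\by(y^{-1}x)\,h$ identifies $\Omega$, up to null sets, with the quotient of $\bigsqcup_kY_k\times X_k\times AM$ by the relations
\[
(y,wx,h)\sim(yw,x,\bh(g_wx)^{-1}h).
\]
In these coordinates $\m$ is $e^{-\delta\tau(y^{-1}x)}d\mu^-(y)\,d\mu^+(x)\,dh$.

\subsection{Cells and charts}
The cylinders $X_w=wX_k$ and $Y_w=Y_jw$ have measure $\asymp e^{-\delta\ell(w)}$ and Carnot--Carath\'eodory diameter $\lesssim e^{-\ell(w)}$. Those with $\ell(w)=t+O(1)$ have bounded overlap, so there are $O(e^{\delta t})$ of them.

Let $\mathcal Z(t)$ be the set of words with $\ell(w)\ge t$ which have no proper prefix with this property. The sets $X_w$ with $w\in\mathcal Z(t)$ are the \emph{cells of level $t$}. They form nested partitions. Cells in $Y_k$ are defined in the same way using suffixes. A cell $I$ always carries the normalized restriction $\mu_I$ of $\mu^\pm$.

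We call the maps
\[
P_y(x)=\pi\bx(y^{-1}x),\qquad P'_x(y)=\pi\by(y^{-1}x)
\]
unstable and stable \emph{charts}. By \eqref{eq:cocycle},
\begin{equation}\label{eq:selfsim}
\begin{aligned}
P_y(wx)&=P_y(we)+\Ad_{\bh(y^{-1}g_w)}P_{yw}(x),\\
P'_x(yw)&=P'_x(ew)+\Ad_{\bh(g_wx)}^{-1}P'_{wx}(y).
\end{aligned}
\end{equation}
Thus, on a cell of level $t$, a chart is another chart followed by a similarity of ratio $\asymp e^{-t}$. By \eqref{eq:kappa}, its image under time reversal, and \eqref{eq:selfsim}, every chart $P$ and every cell $I$ of level $t$ satisfy
\begin{equation}\label{eq:slab}
\mu_I(P^{-1}(H))\lesssim\e^\kappa\quad\text{for every slab $H$ of width }\e e^{-t}.
\end{equation}

\section{Transfer operators with holonomy and the proof of Theorem \ref{thm:main}}\label{sec:transfer}
\subsection{Spectral bounds with holonomy}
Let $\{Z_i\}$ be an orthonormal basis of $\mathfrak a\oplus\mathfrak m$. A unitary representation $(\rho,V)$ of $AM$, possibly infinite dimensional, has \emph{frequency $\beta$} if the spectrum of $\Delta=-\sum d\rho(Z_i)^2$ lies in $[\beta^2/4,\beta^2]$. In that case $\|d\rho(Z)\|\le\beta|Z|$. Put
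\[
\KK(x,y)=\rho(\bh(y^{-1}x))^{-1}.
\]
We identify kernels with integral operators. The following uncertainty principle is proved in \S\S\ref{sec:model}--\ref{sec:extremal}.

\begin{theorem}\label{thm:fup}
Let $\kappa<\kappa_\Gamma$. If $\rho$ has frequency $\beta\ge1$, then $\KK:L^2(Y_k,V)\to L^2(X_k,V)$ has norm $\lesssim\beta^{-\kappa/2}$.
\end{theorem}

Fix $\alpha$ and $\eta$ as in Theorem \ref{thm:main}, and fix $\kappa\in(2\eta,\kappa_\Gamma)$. For $a\in\R$, a function $F:\bigsqcup X_j\to V$ and a word $w$ ending at $k$, define
\[
\MM_wF(x)=1_{X_k}(x)\,e^{-(\delta+a)\tau(g_wx)}\rho(\bh(g_wx))^{-1}F(wx).
\]
Then $\MM_{vw}=\MM_w\MM_v$. The transfer operator with holonomy $\MM$ is the sum of the $\MM_w$ over words with one transition. Put $\cS_t=\sum_{v\in\mathcal Z(t)}\MM_v$.

Fix an integer $r>\dim N^+$ and a small closed ball $U\subset N^+$ containing every $X_k$ in its interior. A family $(F_v)_{v\in\mathcal Z(t)}$ in $C^r(U,V)$ defines a function $F$ by $F(vx)=F_v(x)$. Put
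\[
\|F\|_t^2=e^{-\delta t}\sum_{v\in\mathcal Z(t)}\|F_v\|_{C^r}^2.
\]
For each letter, the formula for $\cS_tF$ defines a $C^r$ function on $U$. Composing with the maps $x\mapsto wx$ turns it into such a family at any large level.

\begin{lemma}\label{lem:step}
If $\rho$ has large frequency $\beta$, $|a|\le\eta$ and $t\ge\log\beta$, then
\[
\|\cS_tF\|_{\log\beta}\lesssim e^{\eta t}\beta^{-\kappa/2}\|F\|_t.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:cocycle}, $\cS_tF(x)=e^{-\delta t}\sum_v\KK(x,y_v)G_v(x)$ with $\|G_v\|_{C^r}\lesssim e^{\eta t}\|F_v\|_{C^r}$. Let $w\in\mathcal Z(\log\beta)$ and $x_0\in X_w$. All derivatives of $x\mapsto wx$ are $O(\beta^{-1})$. Hence replacing $G_v(wx)$ by $G_v(x_0)$ changes the function $x\mapsto\cS_tF(wx)$ by $O(\beta^{-1}e^{\eta t}\|F\|_t)$ in $C^r$. This is acceptable because $\kappa\le1$.

For $y\in Y_v$, write $\KK(wx,y_v)=C(x,y_v)\KK(x_0,y)C'(x_0)$, where
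\[
C(x,y')=\KK(wx,y')\KK(x_0,y')^{-1},\qquad C'(x')=\KK(x',y)^{-1}\KK(x',y_v).
\]
Both have the form $\rho(\exp(Z/\beta))$ with $Z$ bounded in $C^\infty$, so all their derivatives are bounded. Average over $y\in Y_v$. After inserting cutoffs, expand $C(x,y')$ in a Fourier series in $y'$, and $C'(x')G_v(x')$ in a Fourier series in $x'$. The $C^r$ norm of the main term is then at most
\[
\sum_ic_i|\KK f_i(x_0)|,\qquad\text{where }\sum_ic_i\lesssim1,\quad|f_i|\lesssim\sum_v\|G_v\|_{C^r}1_{Y_v},
\]
and neither $c_i$ nor $f_i$ depends on $w$ or $x_0$. Take the $L^2$ norm in $x_0$ and apply Theorem \ref{thm:fup}.
\end{proof}

Let $|F|_\alpha=\sup_we^{\alpha\ell(w)}\operatorname{osc}_{X_w}F$, and let $C^\alpha$ be the space with norm $\|F\|_\infty+|F|_\alpha$.

\begin{proposition}\label{pro:resolvent}
Suppose that $\rho$ has sufficiently large frequency $\beta$, and that $\|F\|_\infty\le\beta^{-\alpha}$ and $|F|_\alpha\le1$. The series $\sum_w\MM_wF$, regrouped as in \eqref{eq:regroup} below, converges in $L^1$ uniformly for $|a|\le\eta$. Its sum has $L^1$ norm $\lesssim\beta^{\eta-\alpha}$.
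\end{proposition}

\begin{proof}
Write $F=\sum_{i\ge0}F_i$, where $F_i$ is constant on the cells of level $t_i=i+\log\beta$ and $\|F_i\|_\infty\lesssim e^{-\alpha t_i}$. Let $\mathcal R_t$ be the sum of the $\MM_w$ over words with no prefix in $\mathcal Z(t)$. Since
\begin{equation}\label{eq:L1}
\|\MM_wF\|_{L^1}\lesssim e^{\eta\ell(w)}\int_{X_w}|F|\,d\mu^+,
\end{equation}
the norm of $\mathcal R_t$ on $L^1$ is $O(e^{\eta t})$. Cutting words successively gives
\begin{equation}\label{eq:regroup}
\sum_w\MM_wF=\sum_{i\ge0}\Bigl(\mathcal R_{t_i}F_i+\mathcal R_{t_0}\sum_{j\ge0}\cS_{t_0}^j\cS_{t_i}F_i\Bigr).
\end{equation}
By Lemma \ref{lem:step}, $\cS_{t_0}$ has norm $O(\beta^{\eta-\kappa/2})\le1/2$ with respect to $\|\cdot\|_{t_0}$. So the $i$th term is $O(e^{(\eta-\alpha)t_i})$ in $L^1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We use the Laplace transform method of Pollicott \cite{Pol85}. Let $\phi$ and $\psi$ have norm $1$.

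Let $\chi_0$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and let $\tau_1(x)$ be the first return time. The function $\chi=\chi_0(\tau(h))-\chi_0(\tau(h)-\tau_1(x))$ has compact support and sums to $1$ over each equivalence class. Put $\tilde\phi=\chi\cdot\phi\circ\Pi$, $\tilde\psi=\chi\cdot\psi\circ\Pi$ and
\[
\Psi(x,h)=\int\tilde\psi(y,x,h)e^{-\delta\tau(y^{-1}x)}d\mu^-(y).
\]
For large $t$, unfolding gives
\[
\mathcal C_{\phi,\psi}(t)=\sum_w\iiint\tilde\psi(y,wx,\bh(g_wx)h)\,\tilde\phi(yw,x,ha_t)\,e^{-\delta\tau(y^{-1}g_wx)}\,dh\,d\mu^+d\mu^-.
\]
Only words with $\ell(w)=t+O(1)$ contribute, so replacing $yw$ by $y_w$ costs $O(e^{-\alpha t})$. By telescoping, $\tilde\phi(y_w,\cdot)=\sum_v\phi_v$, where $v$ runs over the suffixes of $w$, the function $\phi_v$ depends only on $v$, and $|\phi_v|\lesssim e^{-\alpha\ell(v)}$. Hence $\mathcal C_{\phi,\psi}(t)=\mathcal C_0(t)+O(e^{-\alpha t})$, where for any $a>0$,
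\begin{equation}\label{eq:C0}
\mathcal C_0(t)=e^{at}\sum_v\iint\Bigl(\MM_v\sum_w\MM_w\Psi^a\Bigr)(x,h)\,\phi_v^{-a}(x,ha_t)\,dh\,d\mu^+.
\end{equation}
Here $F^a=e^{a\tau(h)}F$, and $\rho$ is the left regular representation on $L^2(AM)$. By \eqref{eq:L1} and $\eta<\alpha$, for $|a|\le\eta$ the sum over $v$ is bounded by a constant times the $L^1$ norm of the inner sum.

Take the Fourier transform in $A$, writing $\hat F_z(x,m)=\int e^{zs}F(x,a_sm)\,ds$. We get $\mathcal C_0(t)=\frac1{2\pi i}\int_{\Re z=a}e^{zt}\Theta(z)\,dz$, where
\[
\Theta(z)=\sum_v\iint\bigl(\MM_{z,v}(1-\MM_z)^{-1}\hat\Psi_z\bigr)\,\hat\phi_{v,-z}\,dm\,d\mu^+,
\]
and the subscript $z=a+ib$ refers to the representation $e^{ib\tau}\otimes L^2(M)$.

On a fixed $M$-type we have
\[
|\MM_{z,w}F|_\alpha\le Ce^{-(\delta+a+\alpha)\ell(w)}|F|_\alpha+C_{z,w}\|F\|_\infty.
\]
By Hennion's theorem \cite{Hen93}, the essential spectral radius of $\MM_z$ on $C^\alpha$ is therefore less than $1$ for $\Re z>-\alpha$. By the analytic Fredholm theorem, $(1-\MM_z)^{-1}$ is meromorphic there, with polar parts of finite rank.

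At large frequency, \eqref{eq:regroup} is holomorphic in $z$ and equals the Neumann series for $\Re z>0$. So it represents the resolvent throughout $|\Re z|\le\eta$. It follows that this strip contains only finitely many poles, for all $M$-types together. On each $M$-type, the resolvent from $C^\alpha$ to $L^1$ grows at most polynomially in $b$. Increasing $\eta$ slightly, we may assume that no pole lies on $\Re z=-\eta$.

First replace $\Psi$ by its right convolution with an $M$-finite function in $C_c^\infty(AM)$. We can then move the contour to $\Re z=-\eta$. By Plancherel's theorem, the new integral is \eqref{eq:C0} with $a=-\eta$ and with the continued resolvent in place of $\sum_w\MM_w$.

Decompose $\Psi^{-\eta}$ spectrally into a part of bounded frequency and parts $\Psi_\beta$ of large dyadic frequency $\beta$. The first involves finitely many $M$-types and a compact range of $b$, so it contributes $O(e^{-\eta t})$. H\"older continuity in $h$ gives $\sup_x\|\Psi_\beta(x)\|_{L^2(AM)}\lesssim\beta^{-\alpha}$, and H\"older continuity in $x$ gives $|\Psi_\beta|_\alpha\lesssim1$. By Proposition \ref{pro:resolvent}, these parts contribute
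\[
\lesssim e^{-\eta t}\sum_\beta\beta^{\eta-\alpha}\lesssim e^{-\eta t}.
\]
The bounds are uniform along an approximate identity, and the residues involve only finitely many $M$-types. We may therefore remove the convolution.

The residues are finite sums of terms $t^ke^{zt}l(\phi)l'(\psi)$ with $\Re z\le0$. By mixing \cite{Win15}, those with $\Re z=0$ add up to $\m(\phi)\m(\psi)$.\qed

\section{Model kernels and the proof of Theorem \ref{thm:fup}}\label{sec:model}
A \emph{model kernel of depth $L$} is a function
\[
K(x,y)=\exp i\omega(P_{y_0}(x),P'_{x_0}(y))
\]
on some $X\times Y=X_j\times Y_k$, where $\omega$ is a real bilinear form on $\s^+\times\s^-$ of norm $e^L$. We write $\mu$ for the normalized measure on $X$.

\begin{theorem}\label{thm:scalar}
For every $\kappa<\kappa_\Gamma$, all model kernels of depth $L$ satisfy $\|K\|^2\lesssim e^{-\kappa L}$.
\end{theorem}

\subsection{Submultiplicativity}
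Let $q\ge2$ be an even integer, let $p=2q$, and let $\|\cdot\|_p$ be the Schatten norm. Define a norm $[\,\cdot\,]$ by
\[
[K]^p=\sup_{E\subset X}\frac{\|1_EK\|_p^p}{\mu(E)}.
\]
If $|K|\le1$, then $\|1_EK\|_2^2\le\mu(E)$, and so
\begin{equation}\label{eq:compare}
\|K\|^p\le[K]^p\le\|K\|^{p-2},\qquad\|1_EK\|_p^p\le\mu(E)^q.
\end{equation}

Call two kernels \emph{equivalent} if their ratio is a product of unimodular functions of one variable and a factor $\exp i\sum a_l(x)b_l(y)$ with boundedly many bounded real terms. Expanding the exponential shows that equivalent kernels have comparable norms of all three kinds. This remains true after multiplying both by the same function. By \eqref{eq:selfsim}, the restriction of a model kernel to a product of cells of levels $s$ and $s'$ is equivalent to a model kernel of depth $L-s-s'+O(1)$, up to bounded changes of density.

Let $I$ and $I'$ run over finite partitions of $X$ and $Y$. Consider a kernel
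\begin{equation}\label{eq:product}
\kA^I(x,I')\,D(I,I')\,\kB^{I'}(I,y),\qquad x\in I,\ y\in I',
\end{equation}
where $|D|=1$ and the other factors are bounded by $1$. As an operator it is a composition $\kA D\kB$ through the space of functions of $(I,I')$, with $\kA=\bigoplus_I\kA^I$ and $\kB=\bigoplus_{I'}\kB^{I'}$. Suppose that $[\kA^I]^p\le Z_1$ and $[\kB^{I'}]^p\le Z_2$ for all $I,I'$. Matrix entries below refer to the natural orthonormal bases.

\begin{lemma}\label{lem:trace}
Let $E\subset X$. Then $1_E\kA D\kB$ is a sum of $O(1+\max_I\log\mu(I)^{-1})$ operators. For each of them there are positive semidefinite matrices $S^I$ and $T^{I'}$, independent of $D$, with the following properties.
\begin{enumerate}
\item $S^I$ and $T^{I'}$ are coordinate compressions of $(\kA^I)^*1_E\kA^I$ and $\kB^{I'}(\kB^{I'})^*$.
\item $(T^{I'})^q(I,I)\le2Z_2\mu(I)$ whenever row $I'$ of $S^I$ is nonzero.
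\item The $p$th power of the Schatten norm of the operator is at most
\begin{equation}\label{eq:cycle}
\sum_{I,J,I',J'}\nu(I,J,I',J')\,D(I,J')\overline{D(J,J')}D(J,I')\overline{D(I,I')}.
\end{equation}
Here $\nu$ is independent of $D$, and $|\nu|$ is at most the average of
\[
W(I,J,I',J')=|(S^I)^{q/2}(I',J')|^2\,|(T^{I'})^{q/2}(J,I)|^2
\]
and $W(J,I,J',I')$. Moreover $\sum W\le2Z_1Z_2\mu(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $I'$, and let $\mathcal I_0$ be the set of all $I$. Given $\mathcal I_l$, let $T_l^{I'}$ be the compression of $\kB^{I'}(\kB^{I'})^*$ to $\mathcal I_l$, and put
\[
\mathcal I_{l+1}=\{I\in\mathcal I_l:(T_l^{I'})^q(I,I)>2Z_2\mu(I)\}.
\]
Since $\tr(T_l^{I'})^q\le Z_2\mu(\mathcal I_l)$, the measure of $\mathcal I_l$ is at least halved at each step. Let $\Pi_l$ project onto the pairs $(I,I')$ with $I\in\mathcal I_l\setminus\mathcal I_{l+1}$. The required operators are $1_E\kA\Pi_lD\kB$. Put $S=\Pi_l\kA^*1_E\kA\Pi_l=\bigoplus S^I$ and $T=\bigoplus T_l^{I'}$. Then (1) and (2) hold.

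Araki's inequality \cite{Ara90} states that $\tr(S^{1/2}TS^{1/2})^{rs}\le\tr(S^{r/2}T^rS^{r/2})^s$ for positive semidefinite matrices, $r\ge1$ and $s>0$. With $r=q/2$ and $s=2$, it gives
\[
\|1_E\kA\Pi_lD\kB\|_p^p=\tr(S^{1/2}DTD^*S^{1/2})^q\le\tr(S^{q/2}DT^{q/2}D^*)^2.
\]
The right side is \eqref{eq:cycle} with
\[
\nu=(S^I)^{q/2}(I',J')\,(T^{J'})^{q/2}(I,J)\,(S^J)^{q/2}(J',I')\,(T^{I'})^{q/2}(J,I).
\]
The bound for $|\nu|$ follows from $2|ab|\le|a|^2+|b|^2$. Finally,
\[
\sum W=\sum_{I,I'}(S^I)^q(I',I')\,(T^{I'})^q(I,I)\le2Z_2\sum_I\mu(I)\tr(S^I)^q\le2Z_1Z_2\mu(E).\qedhere
\]
\end{proof}

For a model kernel of depth $L$ and $0\le t\le L$, let $I_t$ be the cell of level $t$ containing $x$, and let $I'_t$ be the cell of level $L-t$ containing $y$.

\begin{lemma}\label{lem:splice}
Let $0=t_0<\dots<t_m=L$, and let $\chi_i$ be a $\{0,1\}$-valued function of $(I_{t_i},I'_{t_i})$. Then
\[
\|\chi_1\cdots\chi_mK\|\le C^m\prod_{i=1}^m\max\bigl\|\chi_iK|_{I_{t_{i-1}}\times I'_{t_i}}\bigr\|,
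\]
where each maximum is over all pairs of cells. The same inequality holds for $[\,\cdot\,]$ with the extra factor $\prod_i(1+t_i-t_{i-1})$.
\end{lemma}

\begin{proof}
Choose base points $x_I$ and $y_{I'}$ in the cells $I=I_{t_1}$ and $I'=I'_{t_1}$. By bilinearity, $K$ is equivalent to
\begin{equation}\label{eq:split}
K(x,y_{I'})\,\overline{K(x_I,y_{I'})}\,K(x_I,y),
\end{equation}
which has the form \eqref{eq:product}. For the same reason, $\kA^I$ and $\kB^{I'}$ are equivalent to $K|_{I\times Y}$ and $K|_{X\times I'}$. Absorb $\chi_1$ in $\kB$. The other $\chi_i$ depend on $y$ only through $I'$, so they can be absorbed in $\kA$. Now use $\|\kA D\kB\|\le\|\kA\|\|\kB\|$ or Lemma \ref{lem:trace}, and repeat the argument on $I\times Y$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fup} assuming Theorem \ref{thm:scalar}}
We may assume that $\beta$ is large. The identity $y^{-1}x=(y^{-1}x_0)(y_0^{-1}x_0)^{-1}(y_0^{-1}x)$ gives
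\begin{equation}\label{eq:four}
\KK(x,y)=\KK(x,y_0)\,\rho(\bh(\tilde y^{-1}\tilde x))^{-1}\,\KK(x_0,y_0)^{-1}\,\KK(x_0,y),
\end{equation}
where, with $h_0=\bh(y_0^{-1}x_0)$,
\[
\tilde x=\bx(y_0^{-1}x_0)^{-1}\bx(y_0^{-1}x),\qquad\tilde y=h_0\,\by(y_0^{-1}x_0)^{-1}\by(y^{-1}x_0)\,h_0^{-1}.
\]

Suppose that $x=wx'$ and $x_0$ lie in a cell $I=X_w$, that $y=y'v$ and $y_0$ lie in a cell $I'=Y_v$, and that the two levels add up to $\log\beta$. Since $\log\bh(\tilde y^{-1}\tilde x)$ vanishes when either argument is $e$, the second factor in \eqref{eq:four} has bounded derivatives of all orders in $(x',y')$. Expand it in a Fourier series in these variables, and average \eqref{eq:four} over $(x_0,y_0)\in I\times I'$.

Up to bounded scalar multipliers, each term is a composition of $\bigoplus_{I'}\KK|_{X\times I'}$, an operator averaging over $x_0\in I$, and $\bigoplus_I\KK|_{I\times Y}$. The norms of the middle operators are bounded by those of the Fourier coefficients, so they are summable. Thus the operator norm inequality of Lemma \ref{lem:splice}, with all $\chi_i=1$, holds for $\KK$ with $L=\log\beta$.

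Take $m$ equal steps of length $u=L/m$, where $m$ is large and fixed. In all but four of the steps, both cells have level at least $2u$. By \eqref{eq:taylorh} and \eqref{eq:four}, the kernel of such a step is then
\[
\rho(\exp Z(x,y))+O(e^{-u}),\qquad Z=[\pi\tilde y,\pi\tilde x],\quad|Z|\lesssim e^u/\beta,
\]
up to a unitary function of $x$ on the left and a unitary function of $y$ on the right.

We pass to scalar kernels by transference. Let $\chi$ be an $L^2$-normalized bump function at scale $\beta^{-1/2}$ on $\mathfrak a\oplus\mathfrak m$. Define an isometry $\mathcal U:V\to L^2(\mathfrak a\oplus\mathfrak m,V)$ by $\mathcal Uv(H)=\chi(H)\rho(\exp H)v$. The Campbell--Hausdorff formula gives
\[
\|\mathcal U\rho(\exp Z)v-(\mathcal Uv)(\cdot+Z)\|\lesssim\beta^{1/2}|Z||v|,\qquad\partial_i\mathcal U=\mathcal U\,d\rho(Z_i)+O(\beta^{1/2}).
\]
Let $\Pi_0$ be the Fourier projection onto the frequencies $|\Lambda|\le\beta/4$. Using the second estimate twice, we get $\Pi_0\mathcal U\Delta=|\Lambda|^2\Pi_0\mathcal U+O(\beta^{3/2})$. Multiplying by $\Delta^{-1}$ gives $\|\Pi_0\mathcal U\|\le\frac14\|\Pi_0\mathcal U\|+O(\beta^{-1/2})$, so $\|\Pi_0\mathcal U\|\lesssim\beta^{-1/2}$.

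By Plancherel's theorem, the norm of the step is at most $O(e^{-u})$ plus the supremum over $|\Lambda|>\beta/4$ of the norms of the scalar kernels $e^{i\langle\Lambda,Z(x,y)\rangle}$. By \eqref{eq:bracket} and \eqref{eq:selfsim}, these are equivalent to model kernels of depth at least $u-O(1)$. Theorem \ref{thm:scalar} now gives $\|\KK\|\lesssim_m\beta^{-(1-4/m)\kappa/2}$. This suffices, as $m$ and $\kappa<\kappa_\Gamma$ are arbitrary.\qed

\section{Cancellation along stable leaves}\label{sec:cancel}
Let $\mathcal N(t)$ and $Z(t)$ be the suprema of $\|K\|^2$ and $[K]^p$ over all model kernels of depth at least $t$. Lemma \ref{lem:splice} gives
\[
Z(t)\le\bigl((Cs)^pZ(s-C)\bigr)^{\lfloor t/s\rfloor}
\]
for $s\ge1$, and similarly for $\mathcal N$. Hence there are exponents $f$ and $\gamma$ with
\[
\mathcal N(t)=e^{-ft+o(t)},\qquad Z(t)=e^{-\gamma t+o(t)}.
\]
By \eqref{eq:compare}, $\gamma\le qf$. Theorem \ref{thm:scalar} says that $f\ge\kappa_\Gamma$. \emph{In this section and the next, we suppose for a contradiction that $f<\kappa<\kappa_\Gamma$.}

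Put $\kappa_1=(f+\kappa)/2$. Fix $\e>0$ with $\kappa(1-12\e)>\kappa_1$, and put $\e_1=\e^2(\kappa-f)/4$. Then fix $q$ so large that
\begin{equation}\label{eq:q}
\gamma/(q-1)\le f+\e_1<\kappa_1.
\end{equation}

\begin{definition}\label{def:pencil}
A \emph{pencil at scale $u$} is a family of kernels
\[
K_y(x,y')=\exp i\omega\bigl(\pi\xi(x)+e^{-u}Q(\xi(x))c(y),\,P'(y')\bigr),\qquad y\in Y_k,
\]
together with a probability measure $\theta\lesssim e^{\kappa_1u}\mu^-$ on $Y_k$. Here:
\begin{enumerate}
\item $\|\omega\|\asymp e^{2u}$ and $P'$ is a stable chart;
\item $\xi(x)=\bx(x_1hy_1^{-1}x)$ on $X_j$, where $y_1\in Y_j$, and $x_1\in N^+$ and $h\in AM$ are bounded;
\item $c$ is a stable chart followed by a bounded similarity of ratio $\asymp1$.
\end{enumerate}
\end{definition}

Submultiplicativity gives $[K_y]^p\le e^{-2\gamma u+o(u)}$. The aim of this section is to improve this bound on average.

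\begin{proposition}\label{pro:gain}
There exists $\e_2>0$ such that, for all large $u$, every pencil at scale $u$ and every set $F\subset X_j$ satisfy
\[
\int\|1_FK_y\|_p^p\,d\theta(y)\le e^{-(2\gamma+\e_2)u}\mu(F).
\]
\end{proposition}

\subsection{A Dolgopyat estimate}
The following lemma is a weighted form of the induction on scales of Dyatlov--Jin \cite{DJ18}; see also \cite{BLT23}. Let $c_0>0$ be a small constant and let $B$ be a large integer. Let $\nu$ be a complex measure on a ball of radius $O(e^u)$ in $\s^-$. Enclose the ball in a cube of side $c_0B^N$, where $N=u/\log B+O(1)$. Subdivide it $B$-adically into cubes $R$ of generations $0,\dots,N+1$.

\begin{lemma}\label{lem:dolgopyat}
Let $c$ and $\theta$ be as in Definition \ref{def:pencil}. If $B$ is large, one can assign to each cube $R$ a ball $R^*$ of radius $B^{-\e}\operatorname{side}(R)$ such that
\[
\int\Bigl|\int e^{i\langle\Xi,c(y)\rangle}d\nu(\Xi)\Bigr|\,d\theta(y)\lesssim_Be^{-\e'u}\|\nu\|+|\nu|(\mathcal T).
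\]
Here $\mathcal T$ is the set of points which lie in $R\cap R^*$ for at least $6\e N$ cubes $R$, and $\e'>0$ depends on $B$ but not on $u$, $c$, $\theta$ or $\nu$.
\end{lemma}

\begin{proof}
Normalize $\|\nu\|=1$. We use two trees: the cubes, with the measure $|\nu|$, and the cells of levels $i\log B$ for $0\le i\le N+1$, with the measure $\theta$. Call a child \emph{heavy} if its conditional probability is at least $\varrho=B^{-\delta-d-1}$. The other children have total conditional probability $O(1/B)$. So, in either tree, the points with more than $\e N$ non-heavy steps have measure at most $2^{N+1}(C/B)^{\e N}$, which is exponentially small.

Call a cube \emph{thin} if its heavy children lie in a ball of radius $B^{-\e}\operatorname{side}(R)$, and let $R^*$ be that ball. For other cubes choose $R^*$ arbitrarily. Call a cell of generation $i$ \emph{thin} if $c$ maps its heavy children into a slab of width $B^{-i-1+2\e}$. By \eqref{eq:slab}, the points which pass from a thin cell to a heavy child at least $(1-10\e)N$ times have $\theta$-measure
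\[
\lesssim e^{\kappa_1u}C^NB^{-\kappa(1-12\e)N},
\]
which is also exponentially small.

Let $t(\cdot)$ count thin proper ancestors. By the above, we may restrict $\nu$ to the leaves with $t\le7\e N$ and integrate only over the leaves with $t\le(1-9\e)N$. Write the restricted measure as $\varphi|\nu|$, where $|\varphi|\le1$.

Choose $\Xi_R\in R$ and put
\[
G_R(y)=\frac1{|\nu|(R)}\int_Re^{i\langle\Xi-\Xi_R,c(y)\rangle}\varphi\,d|\nu|.
\]
Use the ultrametric in which cells of generation $i$ have diameter at most $B^{-i}$. For $I$ of generation $i$ and $R$ of generation $N+1-i$, put
\[
n(I,R)=\max\bigl(\sup\nolimits_I|G_R|,\ C_0^{-1}B^{1-i}\Lip_I(G_R)\bigr),
\]
where $C_0$ is a large constant. Then $n(I,R)\le1$.

Now let $I$ and $R$ have generations $i$ and $N-i$. Denote their children by $I_a$ and $R_b$, with conditional probabilities $p_a$ and $q_b$. Put $n_b=n(I,R_b)$ and $A^2=\sum q_bn_b^2$. We claim that
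\begin{equation}\label{eq:local}
\sum_ap_an(I_a,R)^2\le A^2,
\end{equation}
and that the right side can be multiplied by $1-c_1$, where $c_1=(\varrho/B)^2$, if neither $I$ nor $R$ is thin.

Write $G_R=\sum q_bz_b$, where $z_b=e^{i\langle\Xi_{R_b}-\Xi_R,c\rangle}G_{R_b}$. On $I$ we have $|G_R|\le A$ and $\Lip(G_R)\lesssim(1+C_0/B)B^iA$. So the Lipschitz term in $n(I_a,R)$ is at most $A/2$, and \eqref{eq:local} follows.

Suppose that the improved bound fails. Then each heavy $I_a$ contains a point $y_a$ with $|G_R(y_a)|^2\ge(1-c_1/\varrho)A^2$. The identity
\[
\sum_bq_b\bigl(n_b^2-|z_b|^2+|z_b-G_R|^2\bigr)=A^2-|G_R|^2
\]
shows that $|z_b(y_a)-G_R(y_a)|\le A/B$ and $n_b\le2A$ for every heavy $R_b$. Since $G_{R_b}$ varies by $O(A/B)$ on $I$, we obtain
\[
G_R(y_{a'})=e^{i\langle\Xi_{R_b}-\Xi_R,\,c(y_{a'})-c(y_a)\rangle}G_R(y_a)+O(A/B).
\]
All these phases are small because $c_0$ is small. Comparing two values of $b$ gives $\langle\Xi-\Xi',c(y)-c(y')\rangle=O(1/B)$ for all points $\Xi,\Xi',y,y'$ of heavy children. If neither $I$ nor $R$ is thin, some such inner product is at least $c_0B^{-1+\e}$. This is impossible for large $B$, which proves the claim.

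Finally, put
\[
\mathcal E_i=\sum_{I,R}\theta(I)\,|\nu|(R)\,n(I,R)^2\,e^{c_1(t(R)-t(I))},
\]
where $I$ and $R$ have generations $i$ and $N+1-i$. By the claim, \eqref{eq:local} always holds with the factor $\exp(-c_1(1-1_{I\text{ thin}}-1_{R\text{ thin}}))$. Hence $\mathcal E_{i+1}\le e^{-c_1}\mathcal E_i$. Also $\mathcal E_0\le e^{7c_1\e N}$. Therefore the integral of $|\int e^{i\langle\Xi,c(y)\rangle}\varphi\,d|\nu||^2$ over $\{t\le(1-9\e)N\}$ is at most $e^{c_1(1-9\e)N}\mathcal E_{N+1}\le e^{-2c_1\e N}$.
\end{proof}

\subsection{Proof of Proposition \ref{pro:gain}}
Split the kernel $\exp i\omega(\pi\xi,P')$ as in \eqref{eq:split}, using cells of level $u$ on both sides. Denote the values of $\xi$ and $P'$ at the base points by $\xi_I$ and $P'_{I'}$. Then $K_y$ is equivalent to $\kA D_y\kB$, where $\kA$ and $\kB$ do not depend on $y$ and
\[
D_y(I,I')=D(I,I')\exp i\omega\bigl(e^{-u}Q(\xi_I)c(y),P'_{I'}\bigr).
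\]
Apply Lemma \ref{lem:trace} with $E=F$ and $Z_1=Z_2=Z$, where $Z=e^{-\gamma u+o(u)}$. There are $O(u)$ terms, so it suffices to treat one. In \eqref{eq:cycle}, the dependence on $y$ is through the factor $e^{i\langle\Xi,c(y)\rangle}$, where
\[
\Xi=(Q(\xi_I)-Q(\xi_J))^{\mathsf T}\lambda,\qquad\langle\lambda,\cdot\rangle=e^{-u}\omega(\cdot,P'_{J'}-P'_{I'}).
\]
Note that $|\lambda|\lesssim e^u$, and that $\Xi$ is unchanged when $(I,I')$ and $(J,J')$ are exchanged. By Lemma \ref{lem:dolgopyat}, it remains to prove that
\begin{equation}\label{eq:trapped}
\sum_{\Xi\in\mathcal T}W\le e^{-\e_1u+o(u)}Z^2\mu(F).
\end{equation}

\emph{Sparse sets carry little weight.} Call a set $\Sigma$ of rows of $\kB^{I'}$, or of columns of $\kA^I$, \emph{sparse} if the restriction of that operator to $\Sigma$ has squared norm at most $e^{-(f+2\e_1)u}$. For a positive semidefinite matrix $T$, writing $T^{q/2}=T^{1/2}T^{(q-1)/2}$ gives
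\[
\sum_{J\in\Sigma}|T^{q/2}(J,I)|^2\le\|1_\Sigma T1_\Sigma\|\,T^{q-1}(I,I).
\]
Put $\sigma=Z^{1/(q-1)}$. We have $t^{q-1}\le\sigma^{-1}t^q+\sigma^{q-2}t$ for $t\ge0$, as well as $T^{I'}(I,I)\le\mu(I)$ and $\tr S^I\le\mu_I(F)$. For the pairs $(I,I')$ which contribute to $W$, it follows that
\[
(T^{I'})^{q-1}(I,I)\le3\sigma^{-1}Z\mu(I),\qquad\tr(S^I)^{q-1}\le2\sigma^{-1}Z\mu_I(F).
\]
Now repeat the estimate of $\sum W$ in Lemma \ref{lem:trace}. If $J$ is confined to a sparse set depending on $(I,I',J')$, or $J'$ to one depending on $(I,I')$, the total weight is
\[
\lesssim e^{-(f+2\e_1)u}\sigma^{-1}Z^2\mu(F).
\]
By \eqref{eq:q}, this is the bound required in \eqref{eq:trapped}.

\emph{Two slabs.} The set of $J'$ with $|\lambda|<e^{(1-\e)u}$ lies in a slab of width $O(e^{-\e u})$. So does the union $\Sigma_1$ of the cells of level $2\e u$ which meet $\{|\pi\xi|\le e^{-\e u}\}$. Enlarge either set to a union of cells of level $\e u$. Apply Lemma \ref{lem:splice}, or its transpose, with $t_1=\e u$, and bound the first factor by its Hilbert--Schmidt norm using \eqref{eq:slab}. The squared norm of the restricted operator is at most
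\[
e^{-\kappa\e u-f(1-\e)u+o(u)}\le e^{-(f+3\e_1)u}.
\]
Thus both sets are sparse.

\emph{The remaining terms.} Fix $(I,I',J')$ with $|\lambda|\ge e^{(1-\e)u}$. We show that the set of $J$ outside $\Sigma_1$ with $\Xi\in\mathcal T$ is sparse. Sort the cells of level $2\e u$ outside $\Sigma_1$ into $O(u)$ classes, on each of which $|\lambda||\pi\xi|\asymp g$ for some number $g$ with $e^{(1-2\e)u}\le g\lesssim e^u$. Fix a class.

Regard $\Xi$ as a function of $x$, by putting $\xi(x)$ in place of $\xi_J$. On a cell of level $s\ge2\e u$, \eqref{eq:Q} and \eqref{eq:nondeg} show that $\Xi$ is an affine function of $\pi\xi$ with linear part of norm $\asymp g$, up to an error
\[
O(|\lambda|e^{-2s})=O(ge^{-s}e^{-\e u}).
\]
To the generation of cubes of side $r$, associate the level $s=\log(g/r)$. If $s\ge2\e u$, the image of a cell of level $s$ meets $O(1)$ of these cubes $R$. Within the cell, the preimage of each $R^*$ lies in a slab of width $O(B^{-\e}e^{-s})$. By \eqref{eq:slab}, the subcells of level $s+\e\log B$ which meet these preimages have conditional measure $O(B^{-\e\kappa})$.

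All but $4\e N+O(1)$ generations satisfy $2\e u\le s\le u-\log B$. Hence each $\Xi\in\mathcal T$ lies in $R\cap R^*$ for at least $\e N$ such generations. Fix $\lceil\e N\rceil$ of them; there are $O(2^N)$ choices. Apply Lemma \ref{lem:splice}, cutting at the corresponding levels $s$ and $s+\e\log B$. Use the Hilbert--Schmidt norm on these steps, and the bound $\mathcal N(t)\lesssim e^{-(f-\e_1)t}$ on the others. After summing over all choices, the squared norm is at most
\[
u^{O(1)}C^Ne^{-(f-\e_1)u}e^{-\e^2(\kappa-f)u}=u^{O(1)}C^Ne^{-(f+3\e_1)u}
\]
for large $u$, where $C$ is independent of $B$. So the set is sparse if $B$ was chosen large enough. This proves \eqref{eq:trapped}.\qed

\section{Proof of Theorem \ref{thm:scalar}}\label{sec:extremal}
We construct pencils which violate Proposition \ref{pro:gain}. The main difficulty is to find one set $F$ which is nearly extremal for all the kernels of a pencil.

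\subsection{A smallest extremal set}
Call a sequence of pairs $(K,E)$, with $K$ a model kernel of depth $L\to\infty$, \emph{extremal} if
\[
\|1_EK\|_p^p\ge e^{-\gamma L-o(L)}\mu(E).
\]
Let $\vartheta$ be the supremum of $\limsup-L^{-1}\log\mu(E)$ over all extremal sequences. By \eqref{eq:compare} and \eqref{eq:q}, $\vartheta\le\gamma/(q-1)<\kappa_1$. By definition,
\begin{equation}\label{eq:minimal}
\text{every extremal sequence satisfies }\mu(E)\ge e^{-\vartheta L-o(L)}.
\end{equation}
By a diagonal argument, fix an extremal sequence with $\mu(E)=e^{-\vartheta L+o(L)}$. Let $P_{y_0}$ be the unstable chart of $K$.

We may take $E$ to be a union of cells of level $L$. Indeed, $K$ is equivalent to a kernel which is constant in $x$ on these cells. By dyadic decomposition we may assume that $E$ occupies a proportion $\asymp\varphi$ of each cell that it meets. Filling the cells multiplies $\|1_EK\|_p^p/\mu(E)$ by $\asymp\varphi^{1-q}$, so $\varphi=e^{-o(L)}$. We now regard $E$ also as a set of words.

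Fix a large integer $m$, and let the \emph{grid} consist of the multiples of $L/m^m$ in $[0,L]$. For grid points $s<t$, let $V_{s,t}$ be the subword of a word of $E$ between its cuts at levels $s$ and $t$. For $u\in\{L/m,\dots,L/m^m\}$ and $w=V_{0,s}$, define the \emph{state} $\sigma_{s,u}$ to consist of the last letter of $w$ and the bounded pair
\[
\bigl(y_0w,\ a_{-s}\bh(y_0^{-1}g_w)\bigr),
\]
rounded to precision $e^{-2u}$. It takes $e^{O(u)}$ values.

We may assume that $E$ is \emph{uniform}: for each of these variables, and for each pair of them, all nonempty fibers in $E$ have the same size up to a factor $e^{o(L)}$. To see this standard fact (compare \cite{ANSTV07}), pigeonhole the dyadic sizes of all the fibers. Then repeatedly delete fibers which have shrunk by a large power of $L$. This leaves a uniform subset of proportion $L^{-O_m(1)}$. Repeating the process partitions $E$ into $L^{O_m(1)}$ uniform sets. One of them is extremal by the triangle inequality, and it has measure $e^{-\vartheta L+o(L)}$ by \eqref{eq:minimal}.

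\subsection{Extremality passes to windows}
A \emph{window} is an interval $[s,t]$ with distinct endpoints in the grid. Let $E_t$ be the union of the cells of level $t$ which meet $E$. For $x\in E$ and $y\in Y$, call the window \emph{good} if
\[
[1_{E_t}K|_{I_s\times I'_t}]^p\ge e^{-\gamma(t-s)-\e_LL}.
\]
Here $\e_L\to0$ so slowly that $\e_LL$ dominates the errors $o(L)$ in the extremality of $E$ and in the asymptotics of $Z$, as well as $\log L$. Let $\mathcal G\subset E\times Y$ be the set where all windows are good.

Order the windows by decreasing length, and split $(E\times Y)\setminus\mathcal G$ according to the first bad window $[s,t]$. Each earlier window contains a positive grid point $r\notin(s,t)$, and its goodness is a function of $(I_r,I'_r)$. We may therefore apply Lemma \ref{lem:splice}, cutting at all grid points outside $(s,t)$. It shows that each piece is negligible compared with $[1_EK]$. Hence
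\begin{equation}\label{eq:good}
[1_{\mathcal G}K]^p\ge e^{-\gamma L-o(L)}.
\end{equation}

In particular $\mathcal G\ne\varnothing$. By \eqref{eq:minimal} and uniformity, $\mu_{I_s}(E_t)\ge e^{-\vartheta(t-s)-o(L)}$ for all windows and all $x\in E$. The product of these quantities over a partition of $[0,L]$ is $e^{o(L)}\mu(E)$, so equality holds up to $e^{o(L)}$. Another application of \eqref{eq:minimal} shows that, in a good window, all of $E_t\cap I_s$ is extremal:
\begin{equation}\label{eq:fiber}
\|1_{E_t}K|_{I_s\times I'_t}\|_p^p\ge e^{-\gamma(t-s)-o(L)}\mu_{I_s}(E_t).
\end{equation}

\begin{lemma}\label{lem:section}
There exists $y$ such that the set of words $\mathcal W=\{x:(x,y)\in\mathcal G\}$ satisfies $|\mathcal W|\ge e^{-o(L)}|E|$.
\end{lemma}

\begin{proof}
Enumerate the grid as $t_0<t_1<\cdots$. Let $n_i(x,y)$ be the number of words of $E$ in $I_{t_i}$ for which, with this $y$, all windows ending after $t_i$ are good. It depends only on $(I_{t_i},I'_{t_{i+1}})$. The first of these numbers is $|\mathcal W|$, and the last is $1$.

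Split $\mathcal G$ according to the dyadic sizes $n_i\asymp N_i$. One of the $L^{O_m(1)}$ pieces still satisfies \eqref{eq:good}. Apply Lemma \ref{lem:splice} to it, where $\chi_i$ requires that the windows ending at $t_i$ are good, that $n_{i-1}\asymp N_{i-1}$, and that $n_i\asymp N_i$. In the $i$th step, $\chi_i$ retains $O(N_{i-1}/N_i)$ cells of level $t_i$. Every factor in the lemma must be extremal, so \eqref{eq:minimal} gives
\[
N_{i-1}/N_i\ge e^{(\delta-\vartheta)(t_i-t_{i-1})-o(L)}.
\]
Multiply these inequalities.
\end{proof}

Fix this $y$. After removing at most half of $\mathcal W$, we may assume that every state of every remaining word is \emph{popular}: a proportion at least $e^{-o(L)}$ of the words of $E$ with that state belong to the original $\mathcal W$.

\subsection{A common set}
Let $H$ denote entropy for the uniform distribution on $E$. For $u=L/m^l$ with $0\le l\le m$, put
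\[
h(u)=L^{-1}\sum_{s\in u\mathbb Z\cap[0,L)}H(V_{s,s+u})\in[0,\delta+o(1)].
\]
By pigeonholing and passing to a subsequence, fix $l\ge1$ with $h(u)-h(mu)\le\delta/m+o(1)$. For $s\in u\mathbb Z\cap[0,L-2u]$, write $V_s=V_{s,s+2u}$ and $\sigma_s=\sigma_{s,u}$, and put
\[
\iota_s=H(V_s)-H(V_s\mid\sigma_s)\ge0.
\]

We have $\sum_sH(V_s)\le2Lh(u)$. On the other hand, by \eqref{eq:cocycle}, a state and the subsequent letters determine any later state up to $O(1)$ possibilities. Cut a window of length $mu$ into windows of length $2u$, of either parity, and apply the chain rule. Its initial state and the leftover ends have entropy $O(u)$, so
\[
\sum_sH(V_s\mid\sigma_s)\ge2Lh(mu)-O(L/m).
\]
Thus \emph{the average of $\iota_s$ is $O(u/m)$}, with a constant independent of $m$.

For a prefix $w=V_{0,s}$ ending at the letter $j$, let $K_w$ be the restriction of $K$ to $X_w\times I'_{s+2u}$, with $X_w$ parametrized by $X_j$. By \eqref{eq:selfsim}, prefixes with the same state give equivalent kernels. Let $F_s\subset X_j$ be the union of the cylinders of all the values of $V_s$ which start at $j$. We claim that for prefixes of words of $\mathcal W$,
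\begin{equation}\label{eq:common}
\|1_{F_s}K_w\|_p^p\ge e^{-2\gamma u-\iota_s-o(L)}\mu(F_s).
\end{equation}

If sets $F^i\subset F$ have multiplicity at most $b$, then
\[
\sum_i\|1_{F^i}T\|_p^p\le b\,\|1_FT\|_p^p.
\]
Indeed, the corresponding norm inequality is clear for $p=2$ and $p=\infty$, and we interpolate. Apply this to the sets of continuations in $E$, up to level $s+2u$, of the prefixes which have the same state as $w$ and a good window $[s,s+2u]$. Up to factors $e^{o(L)}$, uniformity and popularity give the following:
\begin{itemize}
\item the number of these sets is $\exp H(V_{0,s}\mid\sigma_s)$;
\item each has measure $\exp(H(V_s\mid V_{0,s})-2\delta u)$;
\item their multiplicity is at most $\exp H(V_{0,s}\mid\sigma_s,V_s)$.
\end{itemize}
Each of them satisfies \eqref{eq:fiber}. So the left side of \eqref{eq:common} is at least
\[
\exp\bigl(-2\gamma u+H(V_s\mid\sigma_s)-2\delta u-o(L)\bigr).
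\]
By uniformity, $\mu(F_s)\le\exp(H(V_s)-2\delta u+o(L))$, and the claim follows.

\subsection{Construction of the pencil}
Pass to a subset of $\mathcal W$ of proportion $e^{-O(u)}$ on which $\bh(y_0^{-1}g_W)$, for the entire word $W$, is constant up to $e^{-2u}$. This subset has at least $e^{(\delta-\vartheta)L-O(L/m)}$ elements. Apply the chain rule to its uniform distribution, reading the blocks of length $u$ from right to left. Each block has entropy at most $\delta u+O(1)$, and $\vartheta<\kappa_1$. So, for large $m$, a proportion of the blocks which is bounded below independently of $m$ have conditional entropy at least $(\delta-\kappa_1)u$.

We can therefore choose $s$ with $\iota_s=O(u/m)$ such that $V_{s-2u,s-u}$ is one of these blocks. Then there are values $z$ of $V_{s-u,s}$ and $r$ of $V_{s,L}$ which occur together with at least $e^{(\delta-\kappa_1)u}$ values $v$ of $V_{s-2u,s-u}$. For each such $v$, choose a word $w_vzr$ in our subset with $w_v$ ending in $v$. Put $y(v)=y_0w_v\in Y_v$. Let $\theta$ be the average of the normalized measures on the cylinders $Y_v$. By bounded overlap, $\theta\lesssim e^{\kappa_1u}\mu^-$.

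Put
\[
G_v=a_{-s}\bh(y_0^{-1}g_{w_vz})\,(y(v)z)^{-1}.
\]
Then $K_{w_vz}$ is equivalent to $\exp i\omega(\pi\bx(G_vx),P'(y'))$, where the form $\omega$ and the chart $P'$ are independent of $v$, and $\|\omega\|\asymp e^{2u}$. Let $x_*=\bx(g_r)$. By \eqref{eq:cocycle},
\[
\bh(y_0^{-1}g_{w_vzr})=a_s\,\bh(G_vx_*)\,\bh(g_r),
\]
so $\bh(G_vx_*)$ is independent of $v$ up to $O(e^{-2u})$. Fix one value $v_0$ and put
\begin{gather*}
h_*=\bh(G_{v_0}x_*),\qquad G_*=\bx(G_{v_0}x_*)^{-1}G_{v_0},\\
n_v=h_*\,\by(G_vx_*)^{-1}\by(G_{v_0}x_*)\,h_*^{-1}.
\end{gather*}
Then
\[
G_v=\bx(G_vx_*)\cdot\bh(G_vx_*)h_*^{-1}\cdot n_vG_*.
\]

We have $\by(G_vx_*)=\by(y(v)^{-1}g_zx_*)$ and $\ell(z)=u+O(1)$. By \eqref{eq:cocycle} and \eqref{eq:selfsim}, it follows that $|n_v|\lesssim e^{-u}$ and $\pi n_v=e^{-u}c(y(v))$, where $c$ is the chart $P'_{zx_*}$ followed by a bounded similarity of ratio $\asymp1$. Put $\xi(x)=\bx(G_*x)$. Then \eqref{eq:taylorx} gives, for every $y\in Y_v$,
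\[
\pi\bx(G_vx)=\pi\bx(G_vx_*)+\pi\xi(x)+e^{-u}Q(\xi(x))c(y)+O(e^{-2u}).
\]
Thus $K_{w_vz}$ is equivalent to the kernel $K_y$ of a pencil, and the constants in Definition \ref{def:pencil} are independent of $m$. By \eqref{eq:common},
\[
\int\|1_{F_s}K_y\|_p^p\,d\theta(y)\ge e^{-2\gamma u-O(u/m)-o(L)}\mu(F_s).
\]
Choose $m$ large in terms of $\e_2$ and let $L\to\infty$. This contradicts Proposition \ref{pro:gain}. Hence $f\ge\kappa_\Gamma$, which proves Theorem \ref{thm:scalar}, and with it Theorems \ref{thm:fup} and \ref{thm:main}.\qed

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}
Let $\mathbb K=\R$, so that $N^+=\R^{n-1}$, and suppose that the expansion holds with rate $\eta$. Choose $\phi\ne0$ annihilated by $\m$ and by all the $l_j$, and take $\psi=\overline{\phi(\cdot\,a_t)}$. Then $\|\psi\|_{C^{0,\alpha}}\lesssim e^{\alpha t}$ and $\mathcal C_{\phi,\psi}(t)=\m(|\phi|^2)$. Hence $\eta\le\alpha$.

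Let $\mathcal H$ be the closure of the smooth functions in $C^{0,\alpha}(\Omega)$. The group $AM$ acts continuously on it. Let $\mathcal H_0$ consist of the $\phi\in\mathcal H$ with $|\mathcal C_{\phi,\psi}(t)|\lesssim_\phi e^{-\eta t}\|\psi\|_{C^{0,\alpha}}$. This subspace is $AM$-invariant. It contains a closed subspace of finite codimension, so it is closed and of finite codimension, and the bound is uniform on its unit ball.

Some element of $C_c^\infty(AM)$, with support $\mathcal O$, acts as the identity on the finite dimensional space $\mathcal H/\mathcal H_0$. Consequently, for smooth $\phi,\psi\ge0$,
\[
\mathcal C_{\phi,\psi}(t)\lesssim\m(\psi)\sup_{g'\in\Omega}\int_{\mathcal O}\phi(g'h)\,dh+e^{-\eta t}\|\phi\|_{C^1}\|\psi\|_{C^1}.
\]

Let $0\le F\lesssim1$ be a Borel function on $\Omega$, and let $F_\e$ be its supremum over balls of radius $\e$. Thicken the unit unstable ball at $g\in\Omega$ by $\e$ in the directions of $N^-AM$, which the flow does not expand. The resulting box has measure $\asymp\e^{\delta+\dim AM}$. Let $\psi$ be a smoothed indicator function of the box, and let $\phi$ be a smoothing of $F_{C\e}$, both at scale $\e$. The local product structure of $\m$ gives
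\begin{equation}\label{eq:leaf}
\int_{|x|\le1}F(gxa_s)\,d\mu_g^+(x)\lesssim\sup_{g'\in\Omega}\int_{\mathcal O}F_{C'\e}(g'h)\,dh+\e^{-n-1-\dim AM}e^{-\eta s}.
\end{equation}
Put $\eta_1=\eta/(n+2+\dim AM)$ and $\e=e^{-\eta_1t}$, with $t$ large. The last term is then at most $\e$ for $s\ge t$.

First take $s=t$, and let $F$ be the indicator function of the unit unstable ball at $ga_t$. The left side of \eqref{eq:leaf} is $\gtrsim e^{-\delta t}$. The right side is $O(\e)$, since $AM$ is transverse to $N^+$. Thus $\eta_1\le\delta$, which settles the case $n=2$.

Now let $n\ge3$. For a unit vector $w$, take
\[
F(g')=\mu_{g'}^+\{x:e^{-1}\le|x|\le1,\ |\langle x,w\rangle|\le\e\}.
\]
Then $F_{C'\e}(g')\lesssim\mu_{g'}^+\{x:1/3\le|x|\le2,\ |\langle x,w\rangle|\lesssim\e\}$. Averaging over $M=\operatorname{SO}(n-1)$ shows that the right side of \eqref{eq:leaf} is $O(\e)$ for $s\ge t$.

Let $\Sigma$ be the intersection of the unit ball with a slab of width $e^{-3t}$ normal to $w$. For $x\in\Sigma$ in the support of $\mu_g^+$ and $t\le s\le2t$, rescaling gives
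\[
\mu_g^+\{x'\in\Sigma:e^{-s-1}\le|x'-x|\le e^{-s}\}\lesssim e^{-\delta s}F(gxa_s).
\]
Integrate in $x$ and sum over $s=t,t+1,\dots$ up to $2t$. Using the Cauchy--Schwarz inequality on cubes of side $\asymp e^{-t}$ for the lower bound, we get
\[
e^{-\delta t}\mu_g^+(\Sigma)^2\lesssim(\mu_g^+\times\mu_g^+)\{(x,x')\in\Sigma^2:|x-x'|\le e^{-t}\}\lesssim e^{-\delta t}\e+e^{-2\delta t}.
\]
Hence $\mu_g^+(\Sigma)\lesssim e^{-\eta_1t/2}$, and so $\kappa_\Gamma\ge\eta_1/6$. Together with Theorem \ref{thm:main}, this proves the theorem with $C_n=6(n+2+\dim AM)$.\qed

\end{document}
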